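\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sG}{\mathsf{G}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\disc}{disc}
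\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ad}{\mathrm{ad}}

\title{Equidistribution of Special Points on Mixed Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and main results}

This paper proves the equidistribution form of the Andr\'e-Oort conjecture for every mixed Shimura variety.

Let $S$ be a connected mixed Shimura variety, with its canonical model over a number field $F$. Its special points lie in the locus $S^{\mathrm{spl}}\subset S(\CC)$ where the mixed Hodge structure splits over $\R$. This locus is a bundle of compact nilmanifolds over a pure Shimura variety. The invariant measures on the base and on the fibres define a probability measure $\nu_S$ on it. For a pure Shimura variety or a universal abelian variety we have $S^{\mathrm{spl}}=S(\CC)$, and for $\mathbb G_m$ we get the unit circle. A sequence is \emph{strict} if each proper special subvariety contains only finitely many of its terms.

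\begin{theorem}\label{main}
Let $(x_i)$ be a strict sequence of special points on a connected mixed Shimura variety $S$, and let $L_i\supset F$ be number fields of bounded degree. Then the uniform probability measures on the orbits $\Gal(\overline\Q/L_i)\,x_i$ converge weakly to $\nu_S$.
\end{theorem}

In particular no mass escapes to the boundary. It follows that the Andr\'e-Oort conjecture remains true when the Zariski topology is replaced by the complex topology.

\begin{theorem}\label{topao}
Let $C\subset S(\CC)$ be closed in the complex topology. The special points all of whose conjugates over $F$ lie in $C$ are exactly the special points of a finite union of special subvarieties.
\end{theorem}

When $C$ is an algebraic subvariety defined over $F$, this is the theorem of Pila, Shankar and Tsimerman \cite{PST}, together with its extension to the mixed case by Gao \cite{Gao}.

One of our inputs is recent, and at present is available only in preprint form. It builds on the work of OpenAI \cite{OAI}; the introduction of \cite{Banks} describes a second preprint, with $31/32$ in place of $7/8$.

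\begin{theorem}[Liu {\cite[Theorem 17.1]{Liu}}]\label{zerofree}
No Dedekind zeta function has a zero with $\mathrm{Re}\,s>7/8$.
\end{theorem}

We take this result as stated and use it once, in Lemma \ref{primes}. Any half-plane $\mathrm{Re}\,s>1-\delta$, with $\delta>0$ depending only on the degree of the field, would serve equally well.

For pure Shimura varieties, Theorem \ref{main} was conjectured by Zhang \cite[Conjecture 2.2]{Zhang}, by analogy with the theorem of Szpiro, Ullmo and Zhang \cite{SUZ}. The case of the modular curve is Duke's theorem \cite{Duke}. Further cases have come from three sources:
\begin{itemize}
\item Subconvexity and period formulae, for quaternionic Shimura varieties \cite{Zhang}.
\item Unipotent flows, for strongly special subvarieties of positive dimension \cite{CU}.
\item Rigidity of torus actions, for products of modular and Shimura curves when two fixed primes split in the CM fields \cite{Kh1,ALMW,Saettone}.
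\end{itemize}
For products of two curves there are also analytic arguments which need no fixed split prime \cite{BBK,BBR,Kim}. In the mixed case the closest work is that of Khayutin \cite{Kh2}, on genus orbits in the universal elliptic curve under a splitting condition, and its sequel \cite{HKS} over totally real fields.

The passage from pure to mixed Shimura varieties is not formal. Consider a torsion point of order $q$ on a CM abelian variety. Its conjugates might fail to equidistribute because many of them lie on one real subtorus, and $q$ can be far too large for any fixed level structure to detect this. We exclude it by the following result, in which the sublattice is arbitrary.

\begin{theorem}[Theorem \ref{short}]\label{shortintro}
Fix a pure Shimura variety with compact centre and an automorphic variation of $\Z$-Hodge structure on it. Let $\Lambda_i$ be a sublattice of finite index in the fibre at a special point. If a positive proportion of the Galois conjugates of $\Lambda_i$ contain a nonzero vector of bounded Hodge norm, then $\Lambda_i$ contains a nonzero Hodge substructure of bounded covolume.
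\end{theorem}

We obtain no rate of convergence, and we do not treat non-torsion points of small height in the fibres.

\subsection{Method of proof}

Let $Z$ be a special subvariety of a pure Shimura variety, of large discriminant $\Delta$. We show that its Galois orbit is close to the Galois orbit of a strictly larger special subvariety, uniformly in an auxiliary level structure. Everything else is deduced from this \emph{enlargement theorem}.

As in the work of Linnik and of Edixhoven \cite{Edixhoven}, Frobenius at a split prime moves a point to one of its Hecke neighbours. Theorem \ref{zerofree} supplies about $P/\log P$ split primes of size $P=(\log\Delta)^{O(1)}$. They tend to infinity, so there is no limiting action to which measure rigidity \cite{Lindenstrauss,ELMV} could be applied. Instead we use the fact that there are many of them.

Regard the level structures of a random conjugate at these primes as random variables. After conditioning on enough of them, the rest become nearly independent. This is the pinning argument of \cite{RT}, which is close to the entropy decrement of \cite{Tao}. Moving by a product of split primes multiplies the level structure at a further prime $p$ by a random rational matrix. A closing lemma shows that this matrix is spread over the whole stabilizer $M$ of the short Hodge tensors. The method of Bourgain and Gamburd \cite{BG} then says that the multiplication increases entropy, unless the level structure at $p$ is already uniform. Galois invariance forbids an increase. The resulting uniformity makes the orbit nearly invariant under a Hecke operator of $M$, and property $(\tau)$ finishes the argument.

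\subsection{The unipotent directions}

The Galois group contains many homotheties, as in Lang's approach to the Manin-Mumford conjecture. They move a special point along a polynomial sequence in its nilmanifold fibre. By the theorem of Green and Tao \cite{GT}, this sequence equidistributes unless the point satisfies a rational linear relation of bounded height. In weight $-1$ such a relation need not respect the Hodge structure, but it gives a short vector in the annihilator of a torsion point. Theorem \ref{shortintro} converts this vector into a Hodge substructure, and hence into a special subvariety.

\subsection{Organization of the paper}

There are two parts:
\begin{enumerate}
\item \S2--5: the enlargement theorem.
\item \S6--7: its consequences for pure and mixed Shimura varieties.
\end{enumerate}
In \S2 we state the enlargement theorem and construct random Hecke elements. In \S3 we collect what we need about finite groups. In \S4 we prove the closing lemma, and in \S5 the enlargement theorem. In \S6 we treat pure Shimura varieties and prove Theorem \ref{shortintro}. In \S7 we prove Theorems \ref{main} and \ref{topao}.

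\section{Special Subvarieties and Split Primes}

\subsection{Notation}\label{notation}

The following notation is in force in \S2--6.
\begin{itemize}
\item $(G,X)$ is a pure Shimura datum, $G$ is the generic Mumford-Tate group on a component $X^+$, and the centre of $G(\R)$ is compact. Every rational representation of $G$ then gives a polarizable variation of Hodge structure of weight $0$. We put $\fg=\Lie G$.
\item $K=\prod K_p$ is neat, $\Gamma=G(\Q)^+\cap K$ and $S=\Gamma\backslash X^+$. The number field $F$ contains the reflex field, and $S$ is defined over it. We fix $o\in X^+$ and a Dirichlet fundamental domain $\mathcal F$ centred at $o$.
\item $J$ is a Jordan constant: every finite subgroup of $\mathrm{GL}_{\dim\fg}(\overline\F_p)$ of order prime to $p$ has an abelian subgroup of index at most $J$.
\item $V_0\supset\fg$ is a faithful representation with a $K$-stable lattice and an integral polarization. We put
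\[V=\textstyle\bigwedge^\bullet V_0\oplus\bigwedge^\bullet\End(\fg\oplus\fg^{\otimes J}),\]
with the induced lattice $V_\Z$ and polarization $B$, rescaled on the second summand to be integral. The Hodge norm at $x\in X^+$ is $\|\cdot\|_x$.
\item $\Delta_0$ is a fixed, sufficiently divisible integer. In particular, for $p\nmid\Delta_0$ the group $G$ is reductive over $\Z_p$ and $K_p=G(\Z_p)$.
\item For a connected reductive $N\subset G$, we write $\tilde N$ for the simply connected cover of $N^{\der}$, and $K_N(q)$ for the subgroup of $K\cap N(\A_f)$ acting trivially on $V_\Z/qV_\Z$. We say $N$ is \emph{good at $p$} if its closure in $G_{\Z_p}$ is a reductive group scheme.
\item Implied constants depend only on these data and on a bound for the degree of the field $L$ below. We work along sequences and suppress the index. ``Most'' means with probability $1-o(1)$.
\end{itemize}

\subsection{The enlargement theorem}

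A \emph{special datum} is a pair $Z=(N,X_N^+)$, where $X_N^+=N(\R)^+x_0\subset X^+$ and $N$ is the generic Mumford-Tate group on $X_N^+$. The special subvarieties of $S$ are the images of the $X_N^+$. Put
\[\Sh(N)=N(\Q)^+\backslash\big(X_N^+\times N(\A_f)\big).\]
A number field $L$ is \emph{admissible} if it contains $F$ and the reflex field of $Z$. We then let $\nu_{Z,L}$ be the average, over $\Gal(\overline\Q/L)$, of the invariant probability measures on the conjugates of the neutral component of $\Sh(N)$. We use the same symbol for its images in other Shimura varieties.

A \emph{Hodge tensor} is an element $v\in V_\Z$ fixed by $N$. Its norm is $B(v,v)^{1/2}$ at every point of $X_N^+$. The group $N$ has no nontrivial rational character, so it fixes the Pl\"ucker vector of every $N$-stable rational subspace. For a character $\chi$ of $N_{\overline\Q}$, let $\pi_\chi$ be the equivariant projection of $V_{\overline\Q}$ onto the $\chi$-eigenspace. Thus $\pi=\sum\pi_\chi$ is the orthogonal projection onto the $N^{\der}$-invariants.

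\begin{definition}
The \emph{discriminant} $\Delta(Z)$ is the least positive multiple $\Delta$ of $\Delta_0$ such that $N$ is good at all $p\nmid\Delta$ and every $\Delta\pi_\chi$ preserves $V_\Z\otimes\overline\Z$.
\end{definition}

\begin{theorem}\label{enlarge}
Consider a sequence of special data $Z$, admissible fields $L$ of bounded degree, and positive integers $q$. Suppose that $\Delta=q\Delta(Z)\to\infty$ and $\log q\le(\log\log\Delta)^2$. For all but finitely many terms there are a special datum $Z'=(N',X_{N'}^+)\supset Z$ and a connected reductive group $M$, with $M^{\der}\subset N'\subset M\subset G$, such that:
\begin{enumerate}
\item $\dim Z'>\dim Z$.
\item $M$ fixes every Hodge tensor of $Z$ of norm at most $q$.
\item $\nu_{Z,L}(f)-\nu_{Z',L}(f)\to0$, uniformly over the $1$-Lipschitz functions $f$ on $\Sh(M)/K_M(q)$ with $|f|\le1$.
\end{enumerate}
\end{theorem}

The reflex field of $Z'$ is contained in that of $Z$, so $L$ is admissible for $Z'$.

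\subsection{Random Hecke elements}

In the rest of this section $\Delta$ is any sufficiently large multiple of $\Delta(Z)$. The components of $\Sh(N)/K_N(\Delta)$ form a finite abelian quotient of $N(\A_f)$. The orbit of the neutral component under $\Gal(\overline\Q/L)$ is a subgroup. Let $\mathcal N\subset N(\A_f)$ be its preimage, and put
\[\Omega=N(\Q)^+\backslash\big(N(\R)^+\times\mathcal N\big),\]
with its invariant probability measure. This measure induces $\nu_{Z,L}$ at level $K_N(\Delta)$.

We write $y=(a_\infty,a)$ both for a point of $\Omega$ and for a representative, and put $x_y=a_\infty x_0$, $\|\cdot\|_y=\|\cdot\|_{x_y}$ and $yt=(a_\infty,at)$. If a subgroup $\Lambda\subset V_\Z$ spans an $N$-stable subspace, we put $\Lambda_y=V\cap a(\Lambda\otimes\widehat\Z)$. We write $\min\Lambda_y$ for the least norm of a nonzero vector of $\Lambda_y$, and $V_y$ for $(V_\Z)_y$.

\begin{lemma}\label{primes}
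There are constants $A\ge3$ and $m$ with the following property. Put $P=(\log\Delta)^A$. There is a set $\cP$ of $\gg P/\log P$ primes in $[P,2P]$, not dividing $\Delta$, such that for $p\in\cP$ the group $N_{\Z_p}$ has a split maximal torus with cocharacters $\mu_p,\lambda_p$ satisfying:
\begin{enumerate}
\item $\Omega$ is stable under $\tilde N(\Q_p)$, $\mu_p(p)$ and $\lambda_p(p)$.
\item $\mu_p$ is conjugate to the Hodge cocharacter, for some isomorphism $\overline\Q_p\cong\CC$.
\item The weights of $\lambda_p$ on $V$ lie in $[-m,m]$. We have $\langle\chi,\lambda_p\rangle\ne0$ for each nontrivial character $\chi$ of $N$ occurring in $V$. We have $\langle\chi,\lambda_p\rangle>0$ for each dominant weight $\chi$ of $V$ which is not a character of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the field cut out by the Galois action on the based root datum of $N$. It has bounded degree, is unramified outside $\Delta$, and contains the reflex field $E_0$.

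By Deligne's reciprocity law \cite[\S2.4 and 2.6.3]{Deligne}, the Galois group of $E_0$ acts on the components by translations, through an abelian extension $E_1/E_0$. At a place $\mathfrak p\nmid\Delta$, an element $u\in E_{0,\mathfrak p}^\times$ acts as $\mathrm{Nm}\,\mu(u)^{\pm1}$, where $\mu$ is an integral representative of the Hodge cocharacter. Thus $E_1$ is unramified outside $\Delta$. The Galois closure $L_0$ of $E\cdot(L\cap E_1)$ therefore has bounded degree and $\log|\disc L_0|\ll\log\Delta$.

Theorem \ref{zerofree} and the explicit formula give the prime ideal theorem for $L_0$ with error $O(x^{7/8}\log x\log(\Delta x))$. For large $A$, there are therefore $\gg P/\log P$ primes in $[P,2P]$ which split completely in $L_0$ and do not divide $\Delta$. These form $\cP$.

For $p\in\cP$ the group $N_{\Z_p}$ is split. Each embedding $\iota:E\to\Q_p$ gives a dominant Hodge cocharacter $\mu_\iota$. The element $\mu_\iota(p)^{\pm1}$ acts as a Frobenius which fixes $L\cap E_1$, so it preserves $\Omega$. The group $\tilde N(\Q_p)$ preserves $\Omega$ by strong approximation. Let $\mu_p$ be any one of the $\mu_\iota$.

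Since $N$ is the generic Mumford-Tate group, the $\mu_\iota$ span the cocharacters of $N/N^{\der}$ over $\Q$. So a bounded integer combination of them pairs nontrivially with each nontrivial character of $N$ occurring in $V$. We obtain $\lambda_p$ by adding to it a large, bounded multiple of the sum of the positive coroots.
\end{proof}

A \emph{random Hecke element} is $t=k\lambda_p(p)k^{-1}$, where $p\in\cP$ and $k\in\tilde N(\Z_p)$ are chosen uniformly. The map $y\mapsto yt$ preserves the measure on $\Omega$.

\begin{lemma}\label{sieve}
Let $V'\subset V$ be $N$-stable, let $y\in\Omega$, and let $w\in V'$ be a vector not fixed by $N$, with $\|w\|_y\le e^{\sqrt P}$.
\begin{enumerate}
\item Suppose that $N^{\der}$ acts trivially on $V'$, and that $u\in V_{\widehat\Z}$ is the image of $w$ under an $N$-equivariant isometry of $V'\otimes\A_f$. Then $\Pr_t(u\in tV_{\widehat\Z})\le P^{-1/3}$.
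\item Suppose that $w\in V_y$ and $\|w\|_y\le e^{\sqrt P}\min(V'\cap V_y)$. Then $\Pr_t(w\in V_{yt})\le P^{-1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $\chi\neq1$ with $\pi_\chi w\ne0$, and put $c=B(\pi_\chi w,\pi_{\chi^{-1}}w)$. Complex conjugation inverts the characters of $N$. So each conjugate of $c$ equals $\pm\|\pi_{\chi'}w\|_y^2$ for a conjugate $\chi'$ of $\chi$. It is nonzero and at most $\|w\|_y^2$ in absolute value.

Computing $c$ from $u$ shows that $\Delta^2c$ is an algebraic integer. Hence $c$ is a unit above all but $O(\sqrt P)$ primes of $\cP$. At the remaining primes both $\pi_\chi u$ and $\pi_{\chi^{-1}}u$ are primitive. One of them has positive weight for $\lambda_p$, so $u\notin tV_{\widehat\Z}$.

(2) Put $u=a^{-1}w$. If $w=\pi w$, apply (1) to $\pi V'$. Otherwise $\Delta(w-\pi w)$ is a nonzero vector of $V'\cap V_y$, of norm at most $\Delta\|w\|_y$. So $u'=u-\pi u$ is nonzero modulo all but $O(\sqrt P)$ primes of $\cP$. Fix such a prime.

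The Casimir operator acts on $\ker\pi$ with nonzero eigenvalues of bounded height. Hence $\ker\pi$ has no $\tilde N$-invariants modulo $p$. The $\tilde N_{\overline\F_p}$-span of $u'$ therefore contains a highest weight vector of nonzero weight, and $\lambda_p$ has only positive weights on that vector. Thus the part of $k^{-1}u'$ of positive $\lambda_p$-weight is a nonzero polynomial in $k$ modulo $p$, of bounded degree. It vanishes with probability $O(1/p)$, and it must vanish if $u\in tV_{\widehat\Z}$.
\end{proof}

\subsection{Non-divergence}

A \emph{Hodge sublattice} is a subgroup $\Lambda\subset V_{0,\Z}$ which spans an $N$-stable subspace. Its discriminant $\disc\Lambda=\covol(\Lambda)^2$ is a positive integer, and $\covol\Lambda_y$ does not depend on $y$. The proof of the next lemma follows Eskin and Margulis \cite{EM}.

\begin{lemma}\label{nondiv}
Let $\Lambda$ be a Hodge sublattice with $\disc\Lambda\mid\Delta$. Suppose that $\covol(U\cap\Lambda)\ge\varrho^{\dim U}$ for every $N$-stable $U\subset\Lambda_\Q$. Then $\Pr_y(\min\Lambda_y\le\varrho P^{-s})\ll e^{-s}$ for all $s\ge0$.
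\end{lemma}

\begin{proof}
Put $c=2m+1$. For a rational subspace $U\subset\Lambda_\Q$ define
\[e_y(U)=\log_P\big(\varrho^{-\dim U}\covol(U\cap\Lambda_y)\big)+c\dim U\,\mathrm{codim}\,U,\qquad\Phi(y)=-\min_Ue_y(U)\ge0.\]
Replacing $y$ by $yt$ changes $e_y(U)$ by at most $2m$. The logarithm of the covolume is submodular. So for distinct $U,U'$ of the same dimension,
\[e_y(U)+e_y(U')\ge e_y(U\cap U')+e_y(U+U')+2c\ge-2\Phi(y)+2c.\]
In each dimension there is therefore at most one $U$ with $e_y(U)<-\Phi(y)+c$. Call such a subspace \emph{leading}.

Suppose $\Phi(y)>c$. A leading $U$ then has $e_y(U)<0$, so it is not $N$-stable. It has least covolume in its dimension. By reduction theory, its Pl\"ucker vector is within a constant factor of being shortest in $\bigwedge^{\dim U}\Lambda_y$. The covolume of this lattice and its index in its saturation are $\Delta^{O(1)}$, and the index is prime to $\cP$. Lemma \ref{sieve}(2) gives $e_{yt}(U)\ge e_y(U)+1$, except with probability $P^{-1/3}$. Subspaces which are not leading always satisfy $e_{yt}(U)\ge-\Phi(y)+1$.

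It follows that $\E_t\,e^{\Phi(yt)}\le\frac12e^{\Phi(y)}+O(1)$ for every $y$. Iterate this $j$ times and use the invariance of the measure. For every $T$ we get
\[\textstyle\int\min(e^\Phi,T)\le\int\min\big(2^{-j}e^\Phi+O(1),T\big).\]
Letting $j$ and then $T$ tend to infinity gives $\int e^\Phi\ll1$. Finally, $\min\Lambda_y\ge\varrho P^{-\Phi(y)-O(1)}$.
\end{proof}

Since $L\supset F$, we have $\mathcal N\subset G(\Q)^+K$. So there is a unique $\phi_y\in G(\Q)^+$ with
\[z(y):=\phi_yx_y\in\mathcal F,\qquad\kappa(y):=\phi_ya\in K.\]
Both $z$ and $\kappa$ are functions on $\Omega$, and $\phi_y$ is an isometry from $(V_y,\|\cdot\|_y)$ to $(V_\Z,\|\cdot\|_{z(y)})$. By the theory of Siegel sets, $\dist(z(y),o)\ll1+\log^+(1/\min\fg_{\Z,y})$. Lemma \ref{nondiv} with $\varrho=1$ shows that if $s\to\infty$, then
\begin{equation}\label{cusp}
\dist(z(y),o)\le s\log P\quad\text{for most }y.
\end{equation}

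\section{Expansion in Finite Groups}

Let $\mathbf H$ be an adjoint semisimple group of dimension at most $\dim\fg$ over $\F_p$, where $p$ is large. Put $\mathfrak h=\Lie\mathbf H$ and $\sG=\mathbf H(\F_p)$. The elements of order $p$ generate a normal subgroup $\sG^+$ of bounded index, which is a product of finite simple groups $\mathsf S_i$ of Lie type.

\begin{lemma}\label{nori}
If a subgroup $\mathsf L\subset\sG$ has the same linear span as $\sG$ in $\End(\mathfrak h\oplus\mathfrak h^{\otimes J})$, then $\mathsf L\supset\sG^+$.
\end{lemma}

\begin{proof}
Let $\mathbf L$ be the algebraic group generated by the one-parameter subgroups through the elements of order $p$ in $\mathsf L$. Nori's theorem \cite[Theorem B]{Nori} says that $\mathsf L$ contains every element of order $p$ in $\mathbf L(\F_p)$. The Lie algebra of $\mathbf L$ is stable under $\mathsf L$, hence under $\sG$. So $\mathbf L$ is a product of $\F_p$-simple factors of $\mathbf H$.

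Suppose a factor is missing. The image of $\mathsf L$ in it has order prime to $p$, so its absolutely irreducible representations have dimension at most $J$. But this factor has an absolutely irreducible constituent in $\mathfrak h^{\otimes J}\otimes\overline\F_p$ whose highest weight is $J$ times a highest root. That constituent has dimension greater than $J$, and by hypothesis it stays irreducible under $\mathsf L$. This is a contradiction.
\end{proof}

The next lemma is a version of the Bourgain-Gamburd argument; compare \cite{BGGT}.

\begin{lemma}\label{gap}
For every $c_0>0$ there is $c>0$ such that the following holds for large $p$. Let $\omega$ be a probability measure on $\sG$ giving mass at most $p^{-c_0}$ to every coset of every proper subgroup of $\sG^+$. Then convolution with $\omega$ has norm at most $p^{-c}$ on the orthogonal complement of the $\sG^+$-invariant functions.
\end{lemma}

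\begin{proof}
Split $\omega$ along the cosets of $\sG^+$, translate each piece into $\sG^+$, and add a multiple of the uniform measure to restore its mass to $1$. Then replace it by its convolution with its reflection. After decreasing $c_0$, we may thus assume that $\omega$ is a symmetric probability measure on $\sG^+$. Its convolution powers satisfy the same hypothesis.

Let $\omega'$ be such a power, and suppose $\|\omega'*\omega'\|_2\ge p^{-\epsilon}\|\omega'\|_2$ for a small $\epsilon>0$. The weighted Balog-Szemer\'edi-Gowers lemma \cite[Appendix A]{BGGT} gives a $p^{O(\epsilon)}$-approximate subgroup $\mathsf A$, with $|\mathsf A|\le p^{O(\epsilon)}\|\omega'\|_2^{-2}$, some translate of which has mass at least $p^{-O(\epsilon)}$. So $\mathsf A$ generates $\sG^+$, and its image in each $\mathsf S_i$ has at least $p^{c_0/2}$ elements.

The product theorem \cite{PS,BGT} states that a generating set $\mathsf B$ of $\mathsf S_i$ satisfies $\mathsf B^3=\mathsf S_i$ or $|\mathsf B^3|\gg|\mathsf B|^{1+\epsilon_0}$, with constants depending only on the rank. Hence $\mathsf A^3$ surjects onto each $\mathsf S_i$.

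Suppose that $\mathsf A^j$ surjects onto $\mathsf S_1\times\dots\times\mathsf S_{i-1}$, and project everything to $\mathsf S_1\times\dots\times\mathsf S_i$. If $\mathsf A^{3j}$ met $\mathsf S_i$ trivially, then $\mathsf A^j$ would be the graph of a homomorphism, which is a proper subgroup. So $\mathsf A^{3j+6}$ contains a nontrivial conjugacy class of $\mathsf S_i$. By the product theorem, a bounded power of that class is $\mathsf S_i$. By induction $\mathsf A^{O(1)}=\sG^+$, and so $\|\omega'\|_2^2\le p^{O(\epsilon)}/|\sG^+|$.

A bounded power of $\omega$ therefore has squared norm at most $p^{1/2}/|\sG^+|$. Every nontrivial representation of $\sG^+$ has dimension at least $(p-1)/2$, so the Plancherel formula completes the proof.
\end{proof}

\begin{lemma}\label{flatten}
Let $g,\eta$ be random elements of $\sG$, let $p\to\infty$, and measure entropy in base $p$. Suppose that
\[I(g;\eta)=o(1/\log p),\qquad I(g;g\eta)=o(1).\]
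Suppose also that the law of $g$ is within $o(1)$, in total variation, of a measure $\omega$ as in Lemma \ref{gap}, with $c_0$ fixed. Then the law of $g\eta$ is within $o(1)$ of a $\sG^+$-invariant law.
\end{lemma}

\begin{proof}
By Pinsker's inequality we may assume that $g$ has law $\omega$ and is independent of $\eta$. This changes entropies by $o(1)$, because $|\sG|=p^{O(1)}$. The second hypothesis becomes $H(g\eta)-H(\eta)=o(1)$.

Let $f$ be the density of $\eta$ with respect to the uniform probability measure. Divide $\sG$ into $\{f\le p^c\}$ and $O(\log p)$ dyadic level sets on which $f>p^c$. Such a level set has measure $\alpha\le p^{-c}$. Conditionally on $\eta$ lying in it, the density of $g\eta$ has squared $L^2$-norm $\ll1+p^{-2c}/\alpha\ll p^{-c}/\alpha$. On this piece, multiplication by $g$ thus raises the entropy by at least $c-o(1)$. On the remaining piece it does not lower the entropy. The partition itself has entropy $o(1)$, so concavity gives
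\[H(g\eta)-H(\eta)\ge c\Pr(f(\eta)>p^c)-o(1).\]
Hence $\Pr(f(\eta)>p^c)=o(1)$. The rest of $f$ has $L^2$-norm at most $p^{c/2}$, and Lemma \ref{gap} shows that its convolution with $\omega$ is within $p^{-c/2}$ of an invariant function.
\end{proof}

\section{Entropy and the Closing Lemma}

In this section and the next, $Z,L,q$ and $\Delta=q\Delta(Z)$ are as in Theorem \ref{enlarge}. Entropy $H$ and mutual information $I$ are computed on $\Omega$, in base $P$.

\subsection{Choosing a scale}

For $p\in\cP$ put $\xi_p(y)=\kappa(y)\bmod p^{2m}$. For a list $\Sigma$ of primes put $\xi_\Sigma=(\xi_p)_{p\in\Sigma}$. Let $h(j)$ be the mean of $H(\xi_\Sigma)$ over lists of $j$ independent uniform primes of $\cP$. By submodularity of entropy, $s(j)=h(j+1)-h(j)$ is non-increasing. It is also non-negative and bounded.

Let $D=\dim\End(\fg\oplus\fg^{\otimes J})$. Let $C_0$ be a large integer, to be fixed in Proposition \ref{closing}, and let $r\asymp(\log P)^2$ be a multiple of $C_0^D$. Consider the ranges $[r^{3i},r^{3i+3}]$ for $1\le i\le\log\log P$. The span of the Hodge tensors of norm at most $P^j$ changes at most $\dim V$ times as $j$ grows. So one of these ranges, $[n_0,r^3n_0]$, has the following two properties:
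\begin{itemize}
\item This span is constant for $j$ in the range.
\item $s(n_0)-s(r^3n_0)=o(1)$.
\end{itemize}
Put
\[R=P^{n_0},\qquad n=rn_0,\qquad n_1=r^2n_0.\]
Then $n_1=P^{o(1)}$ and $q\le R$. Let $M$ be the identity component of the subgroup of $G$ fixing all Hodge tensors of norm at most $R$. It contains $N$, and it is reductive because it is stable under a Cartan involution. By the choice of range,
\begin{equation}\label{fixes}
M\text{ fixes every Hodge tensor of norm }P^{O(n)}.
\end{equation}
Put $\fs=\Lie M^{\der}$ and $X_M^+=M(\R)^+x_0$. Let $N'$ be the generic Mumford-Tate group on $X_M^+$, and $Z'=(N',X_M^+)$.

\begin{lemma}\label{groupM}
\begin{enumerate}
\item There is a positive integer $e\le R^{O(1)}$ such that $M$ is good at all $p\nmid e$. Moreover, $e$ clears the denominators of the projections $\pi_\chi$ attached to $M$, and of the orthogonal projections of $\fg$ onto the $\Q$-simple ideals of $\fs$.
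\item $N$ acts nontrivially on every $\Q$-simple ideal of $\fs$, and $M^{\der}\subset N'\subset M$.
\item $\dim Z'>\dim Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{cusp} there is a $y$ with $\dist(z(y),o)\le\log R$. Then $\phi_yM\phi_y^{-1}$ is the identity component of the stabilizer of a tuple of $\dim V$ integral vectors of size $R^{O(1)}$. By generic flatness, the space of such tuples has a fixed finite stratification over $\Z[1/\Delta_0]$ with the following property: on each stratum the identity components of the stabilizers form a smooth closed group scheme, all or none of whose fibres are reductive. Our tuple stays in its stratum modulo every prime not dividing a certain nonzero integer of size $R^{O(1)}$.

The projections are obtained from the tuple by boundedly many operations of linear algebra and factorizations of polynomials of bounded degree. So they have height $R^{O(1)}$. Since $\phi_y=\kappa(y)a^{-1}$ with $a\in M(\A_f)$, these integrality statements pass from $\phi_yM\phi_y^{-1}$ to $M$. This proves (1).

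If $N$ acted trivially on a simple ideal, then by (1) that ideal would be spanned by Hodge tensors of norm $R^{O(1)}$. This contradicts \eqref{fixes}. The group $N'$ is normal in $M$ and contains $N$, so it contains $M^{\der}$.

If $\dim Z'=\dim Z$, then $N=N'$. Parts (1) and (2) give $\Delta(Z)\le\Delta_0e$, so $\log\Delta\le P^{o(1)}$. But $\log\Delta=P^{1/A}$.
\end{proof}

It remains to prove part (3) of Theorem \ref{enlarge}.

\subsection{Labels and the cocycle}

Divide the ball of radius $\log R$ about $o$ into $R^{O(1)}$ cells of diameter at most $1/P$. If $z(y)$ lies in this ball, the \emph{label} of $y$ is
\[b(y)=\big(\text{the cell of }z(y),\ \kappa(y)\bmod q,\ \phi_yM(\Q)^+\big).\]
Otherwise we put $b(y)=\infty$. By \eqref{cusp}, most labels are finite. Up to boundedly many choices, the coset $\phi_yM(\Q)^+$ is determined by the images under $\phi_y$ of the tensors defining $M$. So there are $R^{O(1)}$ labels.

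For each finite label $\beta$ choose a representative $y_\beta$, and put $\phi_\beta=\phi_{y_\beta}$. Define
\[\psi_y=\phi_{b(y)}^{-1}\phi_y\in M(\Q),\qquad g(y,t)=\psi_{yt}\psi_y^{-1}\in M(\Q),\]
with $g(y,t)=\infty$ if one of the two labels is infinite. Then $g(\cdot,t)$ is a function on $\Omega$, and $g(y,tt')=g(yt,t')g(y,t)$ when the labels are finite.

Let $t$ be a product of $k\ge n_0$ Hecke elements at a set $\Sigma$ of distinct primes, or the inverse of such a product. If the labels $\beta=b(y)$ and $\beta'=b(yt)$ are finite, then
\begin{equation}\label{gamma}
\gamma=\phi_{\beta'}\,g(y,t)\,\phi_\beta^{-1}=\kappa(yt)\,t^{-1}\kappa(y)^{-1}\in G(\Q)
\end{equation}
moves $o$ by at most $2\log R$. So $\gamma^{\pm1}$ has height $P^{O(k)}$. Moreover $\xi_\Sigma(y)$ determines $\Gamma\gamma$, and hence determines $\gamma$ up to $R^{O(1)}$ choices. Thus
\begin{equation}\label{determined}
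H\big(g(y,t)\mid\xi_\Sigma(y)\big)=O(n_0).
\end{equation}

Now let $t_1,\dots,t_n$ be independent random Hecke elements, and let $Q$ be the list of their primes. We discard the event, of probability $o(1)$, that two of these primes coincide. For $0\le d\le D$ put
\[k_d=C_0^{d-D}n,\qquad\tau_d=t_1\cdots t_{k_d}.\]
For a rational line $\ell\subset V$, let $|\ell|_y$ be the norm of a generator of $\ell\cap V_y$.

\begin{lemma}\label{lines}
There is a $\theta>0$, independent of $C_0$, such that for each $d$ and most $(y,t_1,\dots,t_n)$, every rational line $\ell$ with $|\ell|_y,|\ell|_{y\tau_d}\le P^{\theta k_d}$ is fixed by $N$.
\end{lemma}

\begin{proof}
Put $k=k_d$, and fix $y$ with finite label. There are at most $P^{2\theta k\dim V}$ lines with $|\ell|_y\le P^{\theta k}$, and they all have $|\ell|_y\ge R^{-O(1)}$. Take one which is not fixed by $N$. Each $t_j$ multiplies $|\ell|_y$ by at least $P^{-2m}$. By Lemma \ref{sieve}(2), it multiplies $|\ell|_y$ by at least $P$, except with probability $P^{-1/3}$. The factors at distinct primes multiply. So $|\ell|_{y\tau_d}\ge P^{k/2}|\ell|_y$ unless at least $k/(4m+2)$ indices are exceptional. That event has probability at most $2^kP^{-k/(12m+6)}$. For small $\theta$, a union bound finishes the proof.
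\end{proof}

\begin{lemma}\label{collision}
For most $(t_1,\dots,t_n)$ the following holds, for each $d$ and each $\Q$-simple ideal $\fs_1$ of $\fs$. The probability that two independent points $y,y'\in\Omega$ satisfy
\[b(y)=b(y')\neq\infty,\qquad b(y\tau_d)=b(y'\tau_d)\ne\infty,\qquad g(y,\tau_d)|_{\fs_1}=g(y',\tau_d)|_{\fs_1}\]
is at most $P^{-k_d/4}$.
\end{lemma}

\begin{proof}
By Markov's inequality, it is enough to bound the mean of this probability by $2P^{-k_d/3}$. Put $\fl=\fs_1\cap\fg_\Z$ and $\delta=\psi_y^{-1}\psi_{y'}$. Then $\delta\fl_{y'}=\fl_y$. The last condition says that $\delta$ acts on $\fs_1$ as $\psi_{y\tau_d}^{-1}\psi_{y'\tau_d}$, so also $\delta\fl_{y'\tau_d}=\fl_{y\tau_d}$. Looking at one prime at a time gives
\begin{equation}\label{same}
\delta\fl_{y't_j}=\fl_{yt_j}\qquad(1\le j\le k_d).
\end{equation}
Note that $\delta$ does not depend on the $t_j$.

\medskip\noindent\emph{Case 1: $N^{\der}$ acts nontrivially on $\fs_1$.}
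Let $p$ be the prime of $t_j$. By Lemma \ref{primes}(3), $\lambda_p$ is non-central in every simple factor of $N^{\der}$. So $\tilde N(\Z_p)$ and $t_j^{-1}\tilde N(\Z_p)t_j$ generate $\tilde N(\Q_p)$, which stabilizes no lattice in $\fs_1\otimes\Q_p$. Hence the stabilizer of $t_j(\fl\otimes\Z_p)$ in $\tilde N(\Z_p)$ is a proper subgroup. Its index is at least $p$, because $\tilde N(\Z_p)$ is generated by pro-$p$ subgroups.

Translate $y'$ by a uniform element of $\prod_{p\in Q}\tilde N(\Z_p)$. This changes neither the law of $y'$, nor its label, nor $\delta$. Condition \eqref{same} confines $k_d$ of the components to cosets of the above stabilizers. So it has probability at most $P^{-k_d}$.

\medskip\noindent\emph{Case 2: $N^{\der}$ acts trivially on $\fs_1$.}
Let $w\in\End(\fs_1)\subset V$ be $e$ times the action of $\delta$, extended by zero on $\fs_1^\perp$. The Hodge structure on $\fs_1$ is constant, and $z(y),z(y')$ lie in the same cell. So $\|w\|_y\ll e$. Put $u=a^{-1}\circ w\circ a'$, where $a'$ is the finite part of $y'$. Then $u$ is integral, and \eqref{same} gives $u\in t_jV_{\widehat\Z}$. If $w$ is not fixed by $N$, Lemma \ref{sieve}(1) bounds the probability of \eqref{same} by $P^{-k_d/3}$.

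Otherwise $y$ and $y'$ are \emph{equivalent}, in the sense that some element of $M(\Q)$ commutes with $N$ on $\fs_1$ and maps $\fl_{y'}$ onto $\fl_y$. For an $n$-element set $\Sigma\subset\cP$, put $t_\Sigma=\prod_{p\in\Sigma}\lambda_p(p)$. We claim that the points $yt_\Sigma$ are pairwise inequivalent.

Indeed, an equivalence between two of them is an $N$-equivariant isometry of $\fs_1$ with denominator $P^{O(n)}$. A multiple of it is a Hodge tensor of norm $P^{O(n)}$. By \eqref{fixes} it commutes with $M$, and as it is an inner automorphism of $\fs_1$ it is the identity. But the lattices $\fl_{yt_\Sigma}$ are distinct, since each $\lambda_p$ is nontrivial on $\fs_1$ by Lemmas \ref{primes}(3) and \ref{groupM}(2). This proves the claim. Each equivalence class therefore has measure at most $\binom{|\cP|}{n}^{-1}\le P^{-n/3}$.
\end{proof}

We now fix $t_1,\dots,t_n$ so that Lemma \ref{lines} holds for most $y$ and Lemma \ref{collision} holds. Let $Q_d$ be the list of the first $k_d$ primes. We may also require that
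\begin{equation}\label{indep}
I(\xi_{Q_{d-1}};\xi_{Q_d\setminus Q_{d-1}})=o(n)\quad(1\le d\le D),\qquad\E_\Sigma\,I(\xi_Q;\xi_\Sigma)=o(n),
\end{equation}
where $\Sigma$ is a random list of $2n_1$ primes. Indeed, the mean of each of these quantities has the form $h(j)+h(j')-h(j+j')$, with $j\le n$ and $j'\le2n_1$. This is at most $O(n_0)+n(s(n_0)-s(r^3n_0))=o(n)$.

\subsection{The closing lemma}

For $g\in M$, let $\rho(g)\in\End(\fg\oplus\fg^{\otimes J})$ act as $g$ on $\fs\oplus\fs^{\otimes J}$ and as zero on the orthogonal complement. Let $\cA_M$ be the $\Q$-span of $\rho(M(\Q))$.

\begin{definition}
A \emph{$d$-coset} is a subspace $\cC=\rho(g)\cA$, where $g\in M(\Q)$ and $\cA\subsetneq\cA_M$ is a unital subalgebra of dimension at most $d$. We write $g'\in\cC$ to mean $\rho(g')\in\cC$.
\end{definition}

The coset determines $\cA$ and $\cA'=\rho(g)\cA\rho(g)^{-1}$, as its right and left stabilizers in $\cA_M$. If $g'\in\cC$, then $\cC=\rho(g')\cA=\cA'\rho(g')$.

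\begin{proposition}\label{closing}
Let $0\le d\le D$. For any family of at most $P^{o(n)}$ $d$-cosets, the probability that $g(y,\tau_d)$ lies in one of them is $o(1)$.
\end{proposition}

\begin{proof}
We use induction on $d$. There are no $0$-cosets. Suppose the statement holds for $d-1$ and fails for $d$. Along a subsequence there is then an event $\mathcal E$, of probability $\gg1$, on which $g(y,\tau_d)$ lies in a member $\cC=\cC(y)$ of the family. We may assume that all the labels appearing below are finite on $\mathcal E$. Put $\cC=\emptyset$ outside $\mathcal E$, so that $H(\cC)=o(n)$. Let $\cA$ and $\cA'$ be the stabilizers of $\cC$.

\medskip\noindent\emph{Step 1: The algebra is small at the starting point.}
Write $\tau_d=\tau_{d-1}\tau'$ and $g(y,\tau_d)=g_2g_1$, where $g_1=g(y,\tau_{d-1})$ and $g_2=g(y\tau_{d-1},\tau')$. Apply \eqref{determined} at the point $y\tau_{d-1}$, to $\tau_{d-1}^{-1}$ and to $\tau'$. Together with \eqref{indep}, this gives $I(g_1;g_2)=o(n)$. The coset
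\[\cC_1=\rho(g_1)\cA=\rho(g_2)^{-1}\cC\]
is a function of $(g_1,\cC)$, and also a function of $(g_2,\cC)$. Hence $H(\cC_1)\le I(g_1;g_2)+2H(\cC)=o(n)$. After removing a set of measure $o(1)$ from $\mathcal E$, the triple $(\cC_1,b(y),b(y\tau_{d-1}))$ takes $P^{o(n)}$ values.

Fix a value of this triple, and let $g,g'$ run over the corresponding values of $g_1$. If the $\rho(g^{-1}g')$ do not generate $\cA$, then all these values lie in one $(d-1)$-coset. By the inductive hypothesis, we may discard the $y$ for which this happens.

For the remaining $y$, \eqref{gamma} shows that $\phi_{b(y)}\cA\phi_{b(y)}^{-1}$ is generated by matrices of height $P^{O(k_{d-1})}$. It is spanned by words of bounded length in them. So the Pl\"ucker line $\ell$ of $\psi_y^{-1}\cA\psi_y$ satisfies $|\ell|_y\le P^{O(k_{d-1})}$, with an implied constant independent of $C_0$.

\medskip\noindent\emph{Step 2: The algebra is small at the end point.}
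Since $\tau'$ and $\tau_{d-1}$ commute, we also have $g(y,\tau_d)=g_4g_3$, where $g_3=g(y,\tau')$ and $g_4=g(y\tau',\tau_{d-1})$. The variable $g_4$ has the same law as $g_1$. Repeat Step 1 with the coset $\cA'\rho(g_4)=\cC\rho(g_3)^{-1}$. Outside a further set of measure $o(1)$, the algebra $\phi_{b(y\tau_d)}\cA'\phi_{b(y\tau_d)}^{-1}$ has height $P^{O(k_{d-1})}$. Now $\psi_{y\tau_d}^{-1}\cA'\psi_{y\tau_d}=\psi_y^{-1}\cA\psi_y$. So the same line satisfies $|\ell|_{y\tau_d}\le P^{O(k_{d-1})}$.

\medskip\noindent\emph{Step 3: The contradiction.}
Fix $C_0$ so large that both bounds are at most $P^{\theta k_d}$. By Lemma \ref{lines}, for most $y\in\mathcal E$ the line $\ell$ is fixed by $N$. By \eqref{fixes} it is fixed by $M$. Thus $\{g\in M:\rho(g)\in\cA\}$ is a proper normal $\Q$-subgroup containing the centre. It therefore acts trivially on some $\Q$-simple ideal $\fs_1$, and $\cC$ determines the action of $g(y,\tau_d)$ on that ideal.

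For some $\fs_1$, this action and the two labels therefore take $P^{o(n)}$ values on an event of probability $\gg1$. By the Cauchy-Schwarz inequality, the probability in Lemma \ref{collision} is at least $P^{-o(n)}$. This contradicts that lemma.
\end{proof}

\section{Proof of the Enlargement Theorem}

Put $\tau=\tau_D$ and $g=g(y,\tau)$. Let $p\in\cP$ be a prime outside $Q$ which does not divide $e$; most primes of $\cP$ qualify. Put $\sG=M^{\ad}(\F_p)$. If $\beta=b(y)$ is finite, then $\kappa(y_\beta)^{-1}\kappa(y)$ lies in $K_M(q)$, and we let $\eta_p(y)$ be its image in $\sG$. It is a function of $b(y)$ and $\xi_p(y)$. If $\beta'=b(y\tau)$ is finite too, then
\begin{equation}\label{mult}
\xi_p(y\tau)=\gamma\,\xi_p(y),\qquad\eta_p(y\tau)=\bar g\,\eta_p(y).
\end{equation}
Here $\gamma$ is as in \eqref{gamma}, and $\bar g$ is the image in $\sG$ of $\kappa(y_{\beta'})_p^{-1}\gamma\,\kappa(y_\beta)_p\in M(\Z_p)$.

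\subsection{Uniformity at one prime}

\begin{proposition}\label{uniform}
For some such $p$, the law of $(b(y),\eta_p(y))$ is within $o(1)$, in total variation, of a law which is $\sG^+$-invariant in the second coordinate.
\end{proposition}

\begin{proof}
\emph{Step 1: Conditioning.}
Choose $j$ uniformly in $[n_0,n_0+n_1)$, and a random list $\Sigma$ of $j$ primes. Let $\Sigma_0$ consist of the first $n_0$ of them. Put
\[Y=\big(b(y),\xi_\Sigma(y)\big),\qquad Y'=\big(b(y\tau),\xi_{\Sigma_0}(y\tau)\big).\]
By \eqref{determined}, the pair $(g,Y')$ has entropy $O(n)$. It does not depend on $\Sigma\setminus\Sigma_0$. Summing over $j$ with the chain rule gives
\[\E_{j,\Sigma,p}\,I(g,Y';\xi_p\mid Y)\ll n/n_1=o(1/\log P).\]
The mean of $H(\xi_p\mid Y)$ is non-increasing in $j$. Comparing it with its average over the next $n_1$ values of $j$, we see that it is at least $s(j+n_1)-H(b)/n_1=s(n_0)-o(1)$. So the non-negative quantity $H(\xi_p\mid b,\xi_{\Sigma_0})-H(\xi_p\mid Y)$ has mean $o(1)$.

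The invariance of the measure under $\tau$, and \eqref{mult}, give
\begin{align*}
H(\xi_p(y\tau)\mid Y,Y')&\le H(\xi_p\mid b,\xi_{\Sigma_0}),\\
H(\xi_p(y\tau)\mid Y,Y',g)&=H(\xi_p\mid Y)-I(g,Y';\xi_p\mid Y)+o(1).
\end{align*}
The last error accounts for the infinite labels. Using also \eqref{determined} and \eqref{indep}, we can fix $j$ and $\Sigma$ so that
\begin{equation}\label{three}
\begin{gathered}
I(g;Y,Y')=o(n),\\
\E_p\,I(g;\xi_p(y)\mid Y,Y')=o(1/\log P),\qquad\E_p\,I(g;\xi_p(y\tau)\mid Y,Y')=o(1).
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 2: Non-concentration over $\Q$.}
Let $\epsilon\to0$ so slowly that $\epsilon n\to\infty$ and $I(g;Y,Y')=o(\epsilon n)$. Remove $D$-cosets from the law of $g$ one at a time, for as long as one of them has remaining mass at least $P^{-\epsilon n}$. This takes at most $P^{\epsilon n}$ steps. By Proposition \ref{closing}, the mass removed is $o(1)$.

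By Markov's inequality for the information density, the event $\Pr(g\mid Y,Y')>P^{\epsilon n/2}\Pr(g)$ also has probability $o(1)$. So for most values of $(Y,Y')$, the conditional law of $g$ dominates a measure $\omega$ on $M(\Q)$, of mass $1-o(1)$, which gives mass at most $1/P$ to every $D$-coset.

\medskip\noindent\emph{Step 3: Non-concentration modulo $p$.}
Fix such a value, normalize $\omega$, and take independent samples $g_0,\dots,g_D$ from it. Consider the algebras generated by $\rho(g_0^{-1}g_1),\dots,\rho(g_0^{-1}g_i)$. As long as this algebra is proper, the next sample enlarges it with probability $1-O(1/P)$. So with probability $1-O(1/P)$ the last algebra is $\cA_M$.

In that case $\cA_M$ has a basis of words of bounded length in the $\rho(g_0^{-1}g_i)$. After conjugation by $\phi_{b(y)}$ these words have height $P^{O(n)}$. So they stay linearly independent modulo all but $O(n)$ primes of $\cP$. The span of $\sG$ has dimension at most $\dim\cA_M$. At the remaining primes, Lemma \ref{nori} therefore shows that the $\bar g_0^{-1}\bar g_i$ generate a group containing $\sG^+$.

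Since $n/|\cP|=P^{-1+o(1)}$, for most $p$ this generation fails with probability at most $P^{-1/2}$. For those $p$, the image of $\omega$ in $\sG$ gives mass at most $P^{-1/(2D+2)}$ to every coset of every proper subgroup of $\sG^+$.

\medskip\noindent\emph{Step 4: Conclusion.}
By \eqref{mult}, \eqref{three} and Step 3, for most $p$ and most values of $(Y,Y')$ the conditional law of $(\bar g,\eta_p(y))$ satisfies the hypotheses of Lemma \ref{flatten}. So the conditional law of $\eta_p(y\tau)$ is nearly $\sG^+$-invariant. We average over the values of $(Y,Y')$ with given $b(y\tau)$, and use that $y\tau$ has the same law as $y$.
\end{proof}

\subsection{Applying property $(\tau)$}

Fix $p$ as in Proposition \ref{uniform}. Let $K'$ be the kernel of $K_M(q)\to\sG$, and let $K^+$ be the preimage of $\sG^+$. Fix $\epsilon>0$, and put $B_\epsilon=\{a_\infty\in M(\R)^+:\dist(a_\infty x_0,x_0)\le\epsilon\}$. For a compact open subgroup $K''\subset M(\A_f)$, translate a random $y\in\Omega$ by a uniform element of $B_\epsilon\times K''$. Let $f_{K''}$ be the density of the result on $[M]=M(\Q)\backslash M(\A)$.

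Suppose that $y,y'$ have the same finite label, and that $\eta_p(y')=\eta_p(y)\bar k$ with $k\in K^+$. Then $\phi_y^{-1}\phi_{y'}\in M(\Q)^+$ carries $y'$ to a point with finite part in $akK'$, whose image in $X_M^+$ is within $1/P$ of $x_y$. The uniform measures on two $\epsilon$-balls with such close centres differ by $o(1)$. So Proposition \ref{uniform} gives $\|f_{K'}-f_{K^+}\|_1=o(1)$. Hence
\begin{equation}\label{between}
\|f_{K''}-f_{K^+}\|_1=o(1)\qquad\text{whenever }K'\subset K''\subset K^+.
\end{equation}

Put $t=\mu_p(p)$. The $p$-component of $K'$ is the product of a central subgroup and the first congruence subgroup. The weights of $\mu_p$ on $\Lie M$ lie in $\{-1,0,1\}$, so $t^{\pm1}$ conjugates the first congruence subgroup into a pro-$p$ subgroup of $M(\Z_p)$. Thus $t^{\pm1}K't^{\mp1}\subset K^+$. It follows that \eqref{between} applies to $K''=K^+\cap tK^+t^{-1}$ and to $t^{-1}K''t$. Since $t$ preserves the measure on $\Omega$, translation by $t$ carries $f_{K''}$ to $f_{t^{-1}K''t}$. So the unit vector $\Psi=\sqrt{f_{K^+}}\in L^2([M])$ satisfies
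\begin{equation}\label{almost}
\|t\Psi-\Psi\|_2=o(1).
\end{equation}

We use property $(\tau)$ in its uniform form \cite{Clozel}, \cite[\S4]{EMMV}. Let $\mathbf H$ be a simply connected, almost $\Q$-simple group of bounded dimension, reductive over $\Z_p$. Let $H_v$ be an almost simple factor of $\mathbf H(\Q_p)$, with hyperspecial subgroup $K_v$. Then the matrix coefficients of $K_v$-fixed unit vectors in $L^2_0(\mathbf H(\Q)\backslash\mathbf H(\A))$ are $O(\Xi^c)$ on $H_v$, where $\Xi$ is the Harish-Chandra function and $c>0$ is uniform. In particular they are $o(1)$ outside $K_v$ as $p\to\infty$.

Let $\mathbf H$ be an almost $\Q$-simple factor of $\tilde M$. Decomposing $[M]$ into $\mathbf H(\A)$-orbits, we get the same bound on the orthogonal complement of the $\mathbf H(\A)$-invariant vectors in $L^2([M])$. By Lemma \ref{groupM}(2), $\mu_p$ is non-central in some factor $H_v$. A bounded power $t^j$ acts on $H_v$ as conjugation by an element $t_v\in H_v\setminus K_v$. Both $\Psi$ and $\Psi'=t_v^{-1}t^j\Psi$ are fixed by $K_v$, and \eqref{almost} gives $\langle t_v\Psi',\Psi\rangle=1-o(1)$. So $\Psi$ is within $o(1)$ of an $\mathbf H(\A)$-invariant vector.

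This holds for every factor $\mathbf H$. Hence $f_{K^+}$ is within $o(1)$, in $L^1$, of its $\tilde M(\A)$-average. On $\Sh(M)/K_M(q)$, that average is a multiple of the invariant measure on each component, and it gives each component the same mass as $\nu_{Z,L}$ does. Since $\Sh(N)\to\Sh(M)$ is defined over $L$, the average is $\nu_{Z',L}$. The smoothing moved points by at most $\epsilon$, so
\[|\nu_{Z,L}(f)-\nu_{Z',L}(f)|\le\epsilon+o(1)\]
for every $f$ as in Theorem \ref{enlarge}(3). As $\epsilon$ is arbitrary, Theorem \ref{enlarge} is proved.\qed

\section{Pure Shimura Varieties and Hodge Lattices}

\subsection{Equidistribution in the pure case}

\begin{theorem}\label{pure}
Theorem \ref{main} holds when $S$ is pure.
\end{theorem}

\begin{proof}
\emph{Step 1: Admissible fields.}
Assume first that we are in the setting of \S\ref{notation}. We show that $\nu_{Z,L}\to\nu_S$ for every strict sequence of special data, with admissible fields of bounded degree. Suppose not. Take a counterexample in which $\nu_{Z,L}(f)$ stays away from $\nu_S(f)$, for a compactly supported Lipschitz function $f$, and in which $\dim Z$ is constant and as large as possible. Then $N\ne G$.

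We claim that $\Delta(Z)\to\infty$. Otherwise, along a subsequence, the projection onto the Hodge tensors has bounded denominator. The Hodge tensors then form a definite lattice of bounded discriminant, and so are spanned by vectors of bounded norm. They are not all fixed by $G$: if the Pl\"ucker vector of $\Lie N$ were fixed, then $N$ would be normal, hence equal to $G$. By \cite{CDK}, the locus in $S$ where some integral vector of bounded norm, not fixed by $G$, is a Hodge class is a finite union of proper special subvarieties. This contradicts strictness.

Theorem \ref{enlarge} with $q=1$ now gives a counterexample of larger dimension, which is a contradiction.

\medskip\noindent\emph{Step 2: Arbitrary fields.}
Galois conjugates of special subvarieties are special, and conjugate special points have isomorphic Mumford-Tate tori \cite[II.4--5]{Milne}, \cite{Orr}. So any sequence of conjugates of a strict sequence is strict. Adjoin to $L$ the splitting field of the Mumford-Tate torus, which has bounded degree. The orbit breaks into boundedly many orbits, and Step 1 applies to each.

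\medskip\noindent\emph{Step 3: Arbitrary groups.}
The statement descends along finite covers, and it is unaffected by a finite extension of $F$. We use the construction of \cite[\S6.3]{PST}. Let $T\subset G^{\ad}$ be a maximal $\Q$-torus through which a point of $X^+$ factors, and let $\tilde T$ be its preimage in $\tilde G$. Let $G_1$ be the quotient of $\tilde G\times\tilde T$ by the diagonal copy of the centre of $\tilde G$. The diagonal map embeds $T$ in $G_1$, and so defines a Shimura datum with compact centre. Replace $G_1$ by the generic Mumford-Tate group. At small enough neat level, its arithmetic group is an arbitrarily small congruence subgroup of $\tilde G(\Q)$. We obtain a finite cover of $S$ as in \S\ref{notation}. The covering map is defined over $\overline\Q$, because it preserves special points.
\end{proof}

\subsection{Short vectors}

We return to the setting of \S\ref{notation}. For a Hodge sublattice $\Lambda$, the law of $\min\Lambda_y$ is determined by $\nu_{Z,L}$. It can be computed on $\Omega$ for any $\Delta$ divisible by $\Delta(Z)$ and by $\disc\Lambda$.

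\begin{theorem}\label{short}
Consider a sequence of special data $Z$, admissible fields $L$ of bounded degree, and Hodge sublattices $\Lambda\subset V_{0,\Z}$. Suppose that the least covolume of a nonzero Hodge sublattice of $\Lambda$ tends to infinity. Then $\min\Lambda_y\to\infty$ in probability.
\end{theorem}

\begin{proof}
Suppose not. Take a counterexample in which $\Pr(\min\Lambda_y\le C)\gg1$ for some constant $C$. Choose it so that the rank of $\Lambda$ is constant and minimal, and, subject to this, so that $\dim Z$ is constant and maximal. Put $q=\disc\Lambda$ and $\Delta=q\Delta(Z)$. Both tend to infinity.

\medskip\noindent\emph{Step 1: The level is small.}
Put $s=(\log\log\Delta)^{1/2}$ and $\varrho=(\log\Delta)^s$. Choose an $N$-stable $U\subset\Lambda_\Q$, possibly zero, which minimizes $\varrho^{-\dim U}\covol(U\cap\Lambda)$. Then $\covol(U\cap\Lambda)\le\varrho^{\dim U}$. In the quotient $\Lambda/(U\cap\Lambda)$, every $N$-stable subspace of dimension $j$ has covolume at least $\varrho^j$.

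Identify the quotient with the orthogonal projection of $\Lambda$ to $U^\perp$. After multiplication by $\disc(U\cap\Lambda)$, it is a Hodge sublattice of discriminant $\Delta^{O(1)}$. Apply Lemma \ref{nondiv} to it, with $\Delta$ replaced by a multiple of size $\Delta^{O(1)}$. We find that, for most $y$, the quotient has no nonzero vector of norm less than $\varrho^{1/2}$. So for most $y$, every vector of $\Lambda_y$ of norm at most $C$ lies in $U$.

Thus $U\cap\Lambda$ is again a counterexample. By minimality of the rank, $U=\Lambda_\Q$ for all but finitely many terms. It follows that $\log q\le(\log\log\Delta)^2$.

\medskip\noindent\emph{Step 2: Enlarging $Z$.}
We can now apply Theorem \ref{enlarge}, and obtain $Z'$ and $M$. The Pl\"ucker vector of $\Lambda$ is a Hodge tensor of norm $q^{1/2}$, so $M$ stabilizes $\Lambda_\Q$. The index of $\Lambda$ in its saturation divides $q$, so $K_M(q)$ stabilizes $\Lambda\otimes\widehat\Z$. Hence $\log\min\Lambda_y$ is a function on $\Sh(M)/K_M(q)$, with bounded Lipschitz constant.

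By Theorem \ref{enlarge}(3), the event $\min\Lambda_y\le2C$ has $\nu_{Z',L}$-measure $\gg1$. Every $N'$-stable subspace is $N$-stable, so $(Z',L,\Lambda)$ is a counterexample. This contradicts the maximality of $\dim Z$.
\end{proof}

\section{Mixed Shimura Varieties}

\subsection{Coordinates and homotheties}

We refer to \cite{Pink} for mixed Shimura data and their canonical models. We may assume that the group $\mathbf P$ of $S$ is the generic Mumford-Tate group. Choose a Levi decomposition $\mathbf P=W\rtimes G$; the centre of $G(\R)$ need no longer be compact. We have
\[\Lie W=W_1\oplus W_2.\]
Here $W_1$ is a polarizable representation of $G$ of type $\{(-1,0),(0,-1)\}$. The space $W_2$ is central in $\Lie W$ and of type $(-1,-1)$, and $G$ acts on it by scalars.

Passing to a finite cover, we assume that the level is $K_W\rtimes K_G$ with $K_G$ neat. Put $\Gamma_W=W(\Q)\cap K_W$, and let $W_{1,\Z}$ be its image in $W_1$. Then $S^{\mathrm{spl}}$ is the image of $W(\R)\times X_G^+$. It fibres over the pure Shimura variety $S_G$, with fibre $\Gamma_W\backslash W(\R)$.

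A special point has the form $x=[wh,1]$, where $w\in W(\Q)$ and $h\in X_G^+$ is special. So the special points are the Hecke translates of the special points of $\Sh(G)$, and their Galois conjugates are special.

Let $x$ run through a strict sequence. Its image in $S_G$ is strict. We record two consequences of strictness, valid for all but finitely many terms.
\begin{enumerate}
\item[(a)] No conjugate of $x$ lies over a given proper special subvariety of $S_G$.
\item[(b)] Let $W'\subsetneq W$ be a given normal $\Q$-subgroup of $\mathbf P$, and let $w'\in W(\Q)$ be given. No conjugate of $x$ has the form $[w''h',1]$ with $w''\in\Gamma_Ww'W'(\Q)$ and $h'\in X_G^+$.
\end{enumerate}
The first follows from \cite{Orr}. For the second, these points lie in a Hecke translate of $\Sh(W'\rtimes G)$. That translate is defined over $F$, and it meets $S$ in a finite union of proper special subvarieties.

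From now on we use only (a) and (b), which are unchanged when $x$ is replaced by a conjugate. Breaking the orbit into boundedly many pieces and passing to a subsequence, we may therefore assume that $L$ contains the reflex field of $h$ and has constant even degree $2d$. We may also assume that it contains any number field fixed in advance.

Let $T\subset G$ be the Mumford-Tate torus of $h$. If $\sigma\in\Gal(\overline\Q/L)$ corresponds to $a\in T(\A_f)$ under the reciprocity map, then $\sigma x=[h,aw^{-1}]$. Choose $\phi\in G(\Q)$ such that $\kappa=\phi a\in K_G$ and $h_\sigma=\phi h$ lies in a fixed Dirichlet domain in $X_G^+$. Then
\begin{equation}\label{coordinates}
\sigma x=[w_\sigma h_\sigma,1],\qquad w_\sigma=\exp(v_\sigma+u_\sigma)\in W(\Q)\cap K_W\,\kappa w\kappa^{-1},
\end{equation}
with $v_\sigma\in W_1$ and $u_\sigma\in W_2$.

Restrict the reciprocity map $\mathrm{Res}_{L/\Q}\mathbb G_m\to T$ to $\mathbb G_m$. This gives a rational cocharacter $\varpi$ of $T$. It is central in $G$, since the image of $T$ in $G^{\ad}$ is anisotropic. Its image in $G/G^{\der}$ depends only on $d$, so $\varpi$ is constant along the sequence. The image of $T$ in $\mathrm{PGL}(W_1)$ is anisotropic too, so $\varpi$ acts on $W_1$ by scalars. Comparing determinants, and inverting $\varpi$ if necessary, we see that $\varpi(b)$ acts by $b^d$ on $W_1$ and by $b^{2d}$ on $W_2$.

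Fix an open subgroup $\mathcal U=\prod\mathcal U_p\subset\widehat\Z^\times$ with $\varpi(\mathcal U)\subset K_G$. The Galois element attached to $b\in\mathcal U$ sends $\sigma x$ to
\begin{equation}\label{homothety}
\big[\exp(b^dv_\sigma+b^{2d}u_\sigma)\,h_\sigma,\,1\big].
\end{equation}
In this formula $b$ may be replaced by any integer sufficiently close to it in $\widehat\Z$.

\subsection{Excluding linear relations}

A \emph{horizontal character} is a homomorphism $\eta:W(\R)\to\R$ of Lie groups with $\eta(\Gamma_W)\subset\Z$. It is given by rational linear forms $\eta_1$ on $W_1$ and $\eta_2$ on $W_2$, where $\eta_2$ vanishes on commutators.

\begin{proposition}\label{relations}
Fix a horizontal character $\eta\ne0$, an integer $c\geq1$ and a compact set $\mathcal K\subset X_G^+$. Then the probability that
\[h_\sigma\in\mathcal K,\qquad c\,\eta_1(v_\sigma)\in\Z,\qquad c\,\eta_2(u_\sigma)\in\Z\]
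tends to zero.
\end{proposition}

\begin{proof}
If $\eta_2\ne0$, apply (b) with $\Lie W'=W_1\oplus\ker\eta_2$ and finitely many $w'$. So assume that $\eta_1\ne0$, and that the probability is $\gg1$ along a subsequence. Consider the annihilators
\[\Lambda_\sigma=\{\alpha\in\End(W_{1,\Z}):\alpha(v_\sigma)\in W_{1,\Z}\}.\]
On our event, $\Lambda_\sigma$ contains a fixed nonzero endomorphism of rank one, with kernel $\ker\eta_1$. Its Hodge norm is bounded, because $h_\sigma\in\mathcal K$.

We apply Theorem \ref{short} to the Siegel datum with group $\mathrm{PGSp}(W_1)$, the representation $V_0=\End(W_1)$, the special point given by $h$, and the lattice $\Lambda=\Lambda_{\mathrm{id}}$. By \eqref{coordinates}, $\Lambda_\sigma$ is the image under $\phi$ of the lattice $\Lambda_y$ with $y=(1,a)$. So, along a subsequence, $\Lambda$ has a nonzero Hodge sublattice of bounded covolume. The same is then true of every $\Lambda_\sigma$.

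Choose $\sigma$ with $h_\sigma\in\mathcal K$. Only finitely many sublattices of $\End(W_{1,\Z})$ have bounded covolume at some point of $\mathcal K$. We may thus assume that this Hodge sublattice of $\Lambda_\sigma$ is a fixed lattice $\Lambda'$. The common kernel $W_1'\subsetneq W_1$ of the elements of $\Lambda'$ is a Hodge substructure at $h_\sigma$. By (a), it is stable under $G$. Since $\Lambda'v_\sigma\subset W_{1,\Z}$, the image of $v_\sigma$ in $W_1/W_1'$ has bounded denominator. This contradicts (b), with $\Lie W'=W_1'\oplus W_2$.
\end{proof}

\subsection{Proof of the main theorems}

We use the following consequence of \cite[Theorems 1.16 and 2.9]{GT}. Fix the nilmanifold $\Gamma_W\backslash W(\R)$, a bound on the degree, and $\delta>0$. There are a constant $C_\delta$ and a finite set of nonzero horizontal characters with the following property. Let $\mathbf g$ be a polynomial sequence in $W(\R)$. Either the average of every Lipschitz function over $\mathbf g(1),\dots,\mathbf g(k)$ differs from its integral by at most $\delta$ times its Lipschitz norm, or one of these characters satisfies
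\[\|\eta(\mathbf g(1))-\eta(\mathbf g(0))\|_{\R/\Z}\le C_\delta/k.\]

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be a smooth, compactly supported function on $S^{\mathrm{spl}}$, and let $\bar f$ be its average along the fibres. By Theorem \ref{pure}, $\E_\sigma\bar f(h_\sigma)\to\nu_S(f)$. We must show that $\E_\sigma\big(f(\sigma x)-\bar f(h_\sigma)\big)\to0$. Only those $\sigma$ with $h_\sigma$ in a fixed compact set $\mathcal K$ contribute. For these, the restrictions of $f$ to the fibres have bounded Lipschitz norm.

\medskip\noindent\emph{Step 1: Progressions of units.}
Fix a large integer $k$. Independently for each prime $p$, choose $(b_p,b_p')\in\Z_p^2$ uniformly, subject to the condition that $b_p+j(b_p'-b_p)\in\mathcal U_p$ for $0\le j\le k$. This condition defines a nonempty open and closed set, which is stable under scaling by $\mathcal U_p$. So each of the elements $b+j(b'-b)$ is uniformly distributed in $\mathcal U$.

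We may therefore replace $f(\sigma x)$ by the average of $f$ over the points \eqref{homothety} with parameters $b+j(b'-b)$, $1\le j\le k$. After approximating $b$ and $b'$ by integers, these points form a polynomial sequence of bounded degree. Put $\Theta(b)=\eta_1(v_\sigma)b^d+\eta_2(u_\sigma)b^{2d}$. Then
\begin{equation}\label{reduce}
\big|\E_\sigma\big(f(\sigma x)-\bar f(h_\sigma)\big)\big|\ll_f\delta+\sum_\eta\Pr\Big(h_\sigma\in\mathcal K,\ \|\Theta(b')-\Theta(b)\|_{\R/\Z}\le C_\delta/k\Big),
\end{equation}
where the set of $\eta$ depends on $\delta$ but not on $k$.

\medskip\noindent\emph{Step 2: Exponential sums.}
By Proposition \ref{relations}, we may assume that the common denominator of the two coefficients of $\Theta$ tends to infinity. We claim that $\Theta(b')-\Theta(b)$ then equidistributes in $\R/\Z$.

Its Fourier coefficient at a fixed integer $l\ne0$ is a product of local integrals, each of absolute value at most $1$. Let $p^i$ be the largest prime power dividing the denominator of $l\Theta$, so that $p^i\to\infty$. By Hua's estimate, the normalized complete exponential sum of a polynomial of degree at most $2d$, whose non-constant coefficients have common denominator $p^i$, is $O(p^{-i/2d})$.

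If $p\to\infty$, the law of $(b_p,b_p')$ is within $O(k/p)$ of the uniform law on $\Z_p^2$, so the integral at $p$ tends to zero. If $p$ is fixed, this law is uniform on a fixed finite union of products of residue classes, and Hua's estimate applies on each of them. This proves the claim.

The upper limit of the right side of \eqref{reduce} is thus at most $\delta+O_\delta(1/k)$. We let $k\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{topao}]
Let $\mathcal S$ be the set of special points all of whose conjugates lie in $C$. Let $Y=Z_1\cup\dots\cup Z_k$ be a minimal finite union of special subvarieties containing $\mathcal S$, with the $Z_j$ as its irreducible components.

By minimality, $\mathcal S\cap Z_j$ is not contained in finitely many proper special subvarieties of $Z_j$. There are only countably many of these, so $\mathcal S\cap Z_j$ contains a sequence which is strict in $Z_j$. Apply Theorem \ref{main} to a connected mixed Shimura variety which is finite over $Z_j$. Since $C$ is closed, it contains the split locus of $Z_j$, and hence all the special points of $Z_j$.

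The same argument shows that $\mathcal S$ is Zariski dense in $Y$. So $Y$ is stable under $\Gal(\overline\Q/F)$. The conjugates of a special point of $Y$ are therefore special points of $Y$, and they all lie in $C$.
\end{proof}

\end{document}
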